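# Secondary terms in all moments of quadratic L-functions, and continuation of Kac–Moody multiple Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Sawin's multiple Dirichlet series, for any symmetrizable Kac–Moody root system and a character of prime-power order, is meromorphic wherever the Weyl–Kac denominator product converges absolutely. This domain is the whole open Tits cone in affine type, and exhausts it as $q\to\infty$ in general. We deduce an asymptotic expansion of the $r$-th moment of quadratic $L$-functions of conductor degree $D$ over $\mathbb F_q[T]$, with error $O(2^{(r+1)D}q^{D/2})$. This gives the expansion conjectured by Diaconu–Goldfeld–Hoffstein and Diaconu–Twiss, to any prescribed order, for all large fixed $q\equiv1 \pmod 4$.

## 1. Introduction

### 1.1. The problem and earlier work

Let $q\equiv1\pmod4$ and put
$$M_r(D)=\sum_{d\ \text{monic, squarefree},\ \deg d=D}L(\tfrac12,\chi_d)^r .$$
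Following Diaconu–Goldfeld–Hoffstein [DGH], Diaconu and Twiss [DT, Conjecture 1.2] conjectured that for $r\ge4$, $N\geq1$ and $(N+1)^{-1}<\Theta<N^{-1}$,
$$M_r(D)=\sum_{k\le N}Q_k(D)\,q^{(\frac12+\frac1{2k})D}+O\big(q^{(1+\Theta)D/2}\big).\tag{1.1}$$
The term $k=1$ is the prediction of Conrey–Farmer–Keating–Rubinstein–Snaith [CFKRS, AK].

Florea [Fl] obtained asymptotics for $r\le4$, and Diaconu [Di] found the term $k=2$ for $r=3$. Diaconu–Paşol–Popa [DPP] obtained all the terms for a *weighted* fourth moment. For general $r$ the best result is due to Bergström–Diaconu–Petersen–Westerland and Miller–Patzt–Petersen–Randal-Williams [BDPW, MPPR]. For odd $D$ it reads
$$M_r(D)=Q_1(D)q^D+O\big(2^{(r+1)D}q^{(1-1/68)D}\big).$$
This is an asymptotic formula when $q>4^{34(r+1)}$. To my knowledge, no error term for $M_r$ with $r\ge4$ has reached the first secondary term.

Behind (1.1) lies the conjecture that Weyl group multiple Dirichlet series of Kac–Moody type continue meromorphically to the Tits cone. Continuation is known in finite type (see [CG]) and in simply-laced affine cases with quadratic characters [BD, Wh, DPP]. In indefinite type it was known only on the convex hull of the Weyl translates of a region of absolute convergence [LZ, PW]. Sawin [Sa] constructed canonical series from perverse sheaves. Their convergence near the origin and their functional equations are proved in [HL, SW], where continuation in infinite type is left open.

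### 1.2. Results

**Theorem A.** *Let $r\ge1$ and $q\equiv 1\pmod 4$. There are quasi-polynomials $Q_k$, depending on $r$ and $q$ and of period dividing $2k$, such that*
$$M_r(D)=\sum_{k\ge1,\ \ 4^{(r+1)k}<q}Q_k(D)\,q^{(\frac12+\frac1{2k})D}+O_{r,q}\big(2^{(r+1)D}q^{D/2}\big).$$
*For odd $D$, the term $k=1$ is the CFKRS main term. In particular, the CFKRS asymptotic holds for $q>4^{r+1}$, and (1.1) holds for $q>4^{(r+1)(N+1)}$.*

For the second theorem, let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix. Fix a symmetric form on the root lattice $\mathbb Z^I$ with $(\alpha_i,\alpha_j)=d_ia_{ij}$, where the $d_i$ are positive integers. Let $n$ be a power of a prime $p$, and assume that $n_i=n/\gcd(n,d_i)\ge2$ for all $i$. Let $q\equiv1$ modulo both $4$ and $2n$. Let $\chi$ and $\xi$ be characters of $\mathbb F_q^\times$ of orders $n$ and $2$. Let
$$Z(x)=\sum_{(f_i)\text{ monic}}a(f)\prod_i x_i^{\deg f_i}$$
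be the series of [Sa] whose coefficients, for $\prod f_i$ squarefree, are
$$a(f)=\prod_i\Big(\frac{f_i'}{f_i}\Big)_{\xi\chi^{d_i}}\prod_{i<j}\Big(\frac{f_i}{f_j}\Big)_\chi^{(\alpha_i,\alpha_j)} .$$
The first factors are normalized Gauss sums, so this is the Weyl group series of order $n$.

Let $\Omega\subset\mathbb C^I$ be the interior of the set on which
$$\sum_{\alpha>0}\operatorname{mult}(\alpha)\,\big|(q^{1/2}x)^\alpha\big|<\infty .$$
Write $\operatorname{mult}^*$ for the root multiplicities of the generalized Cartan matrix $a^*_{ij}=a_{ij}n_j/n_i$. This is the Cartan matrix of the vectors $n_i\alpha_i$.

**Theorem B.** *There are monomials $u_i=c_ix_i^{n_i}$ with $|c_i|=q^{n_i/2}$, and integers $0\le m_b\le\operatorname{mult}^*(b)$, such that the product*
$$\mathcal D(x)=\prod_{0\ne b\in\mathbb N^I}(1-qu^b)^{m_b}$$
*and the power series $\mathcal DZ$ converge absolutely on $\Omega$. In particular $Z$ is meromorphic on $\Omega$.*

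*Let $Z_V$ be obtained from $Z$ by imposing any set of conditions of the form "$f_i$ is squarefree" or "$\gcd(f_i,f_j)=1$". Then $\mathcal DZ_V$ converges for $\sum|x_i|<\frac12q^{-1/2}$.*

For example, in type $A_2$ with $n=2$ one has $\mathcal DZ=(1+qx_1)(1+qx_2)(1-q^2x_1x_2)$.

To describe $\Omega$, put $x_i=q^{-s_i}$ and $\alpha_i(h)=\operatorname{Re}s_i-\frac12$, and write $|\alpha|$ for the height of $\alpha$.

- In affine type, $\Omega$ is the half-space $\delta(h)>0$, which is the whole open Tits cone. So no largeness of $q$ is needed.
- In every type, $\Omega$ contains $\sum|x_i|<q^{-1/2}$, by comparison with a free algebra. Hence it contains the region $\operatorname{Re}s_i>\frac12+\log_q|I|$.
- If $h$ is interior to the Tits cone, then for some $\varepsilon>0$ we have $\alpha(h)\ge\varepsilon|\alpha|$ for all but finitely many $\alpha>0$ [Kac, Proposition 3.12]. So $\Omega$ contains this point once $q^\varepsilon>|I|$.

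**What is not proved.** For a fixed $q$, we obtain only finitely many terms of (1.1). The $Q_k$ are residues of a quotient of convergent power series. Diaconu and Twiss predict that only real roots contribute to these residues. We do not decide whether the factors of $\mathcal D$ at imaginary roots cancel, so we do not verify their closed formulas for $k\ge2$.

### 1.3. Method

Sawin's sheaves correspond to a Nichols algebra $B$ [BFS, KS, SW]. We enlarge $B$ by adjoining Lusztig's divided powers, as in [Lu, AAR]. A weight argument shows that this multiplies $Z$ by $\mathcal D$ (§3).

Modulo $p$, the enlarged algebra is dual to a reduced commutative Hopf algebra, which must be a polynomial ring. Its cohomology in degree $m$ therefore lies in cohomological degrees $o(m)$ (§4). This gives square-root cancellation in the coefficients of $\mathcal DZ$. The squarefree sieve is handled by introducing extra variables (§§2.3, 5).

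The use of shuffle algebras to bound character sums goes back to [ETW].

## 2. Factorizable sheaves

We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and use the theory of weights from [BBD, §5]. Functors are derived and cohomology is geometric. The notation $\gamma\otimes\mathcal F$ means that Frobenius is multiplied by $\gamma$. For power series, $\preceq$ is coefficientwise inequality, and $H_R$ is the Hilbert series of $R$.

### 2.1. Standard families

A *colour set* is a set $C\supseteq I$ with a map $c\mapsto\mu_c\in\mathbb N^I\setminus\{0\}$ that has finite fibres and satisfies $\mu_i=\alpha_i$ for $i\in I$. For finitely supported $e\in\mathbb N^C$, put $|e|=\sum e_c$ and $\mu(e)=\sum e_c\mu_c$.

Let $X_e$ be the affine space of tuples of monic polynomials $(f_c)$ of degrees $e_c$. Let $X_e^\circ$ be the locus where $\prod f_c$ is squarefree. Let $\Delta_e$ be the curve $f_c=(T-z)^{e_c}$, and let $0$ be its point $z=0$. On $X_e^\circ$ put
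$$F_e=\prod_c\operatorname{Res}(f_c',f_c)^{(\mu_c,\mu_c)/2}\prod_{c<c'}\operatorname{Res}(f_c,f_{c'})^{(\mu_c,\mu_{c'})},\qquad L_e=\mathcal L_\chi(F_e)\otimes\operatorname{sgn}\,[|e|],$$
where $\operatorname{sgn}=\mathcal L_\xi(\prod_c\operatorname{disc}f_c)$. In terms of roots $z_a$ with colours $c(a)$,
$$F_e=\pm\prod_{a<b}(z_a-z_b)^{(\mu_{c(a)},\mu_{c(b)})}.$$
Signs and the ordering of $C$ do not matter, since $\chi(-1)=\xi(-1)=1$.

A set of conditions of the form "$f_c$ is squarefree" or "$\gcd(f_c,f_{c'})=1$" (with $c\neq c'$) defines affine open immersions
$$X_e^\circ\xrightarrow{\ \iota\ }V_e\xrightarrow{\ \kappa\ }X_e .$$
A *standard family* is a family of perverse sheaves $\mathcal G_e=\kappa_?\iota_?L_e$, where each $?$ is one of $!$, $!*$, $*$. One example is $IC_e=(\kappa\iota)_{!*}L_e$. Put
$$\mathcal Z_{\mathcal G}(t)=\sum_e\operatorname{tr}\big(\operatorname{Frob},R\Gamma_c(X_e,\mathcal G_e)\big)\,t^e ,$$
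and write $\mathcal Z^C$ for the series of the family $IC$ on $C$. For $C=I$, the complex $IC_e[-|e|]$ is Sawin's. Thus
$$Z(x)=\mathcal Z^I(-x),\qquad Z_V(x)=\mathcal Z_{\kappa_!\iota_{!*}L}(-x).$$

We use three properties of standard families.

*Factorization.* Let $e=e^1+\dots+e^s$. The multiplication map $m\colon\prod X_{e^k}\to X_e$ is étale on the locus where different factors have no common root. On that locus
$$m^*\mathcal G_e\cong(\mathcal G_{e^1}\boxtimes\dots\boxtimes\mathcal G_{e^s})\otimes\mathcal L_\chi\Big(m^*F_e\big/\prod_k F_{e^k}\Big).\tag{2.1}$$
This is compatible with permutations of the factors, with the Koszul sign rule. It is clear for $L$, and follows for $\mathcal G$ by functoriality, as in [Sa, §3].

*Translation.* All subquotients of $\mathcal G_e$ are equivariant under $T\mapsto T+z$, so their cohomology sheaves are geometrically constant along $\Delta_e$. For $e\ne0$, their stalks at $0$ therefore lie in degrees $\le-1$. For a subquotient with no quotient supported on $\Delta_e$, the stalk lies in degrees $\le-2$.

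*Weights.* The sheaf $(\kappa\iota)_*L_e$ has weights $\ge|e|$. Its part of weight $|e|$ is a geometrically semisimple subobject, so it equals $IC_e$. All other composition factors thus have weight $>|e|$. Dually, all factors of $(\kappa\iota)_!L_e$ other than $IC_e$ have weight $<|e|$.

### 2.2. Hopf algebras

The same definitions make sense over the fraction field of the Witt ring $W(\mathbb F_q)$, which we embed in $\mathbb C$.

**Lemma 1.** *For a standard family, $\dim H^k_c(X_e,\mathcal G_e)$ is the same over $\overline{\mathbb F}_q$ and over $\mathbb C$.*

*Proof.* Let $b\colon X_e\to\overline X=\mathbb P^{|e|}/\prod_c S_{e_c}$ be the natural compactification. Blow up the flats of the arrangement in $\mathbb P^{|e|}$ formed by the diagonals and the hyperplane at infinity, in order of dimension. This gives a proper map $\rho\colon\widetilde X\to\overline X$. Here $\widetilde X$ is smooth over $W(\mathbb F_q)$, and the complement of $\rho^{-1}X_e^\circ$ is a relative normal crossings divisor.

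Suppose first that each $?$ is $!$ or $*$. Then $b_!\mathcal G_e$ is a summand of $\rho_*\mathcal F$, where $\mathcal F$ extends the tame rank one sheaf $\rho^*L_e$ by $!$ or $*$ across each boundary component. Étale locally, $\mathcal F$ is an external product of extensions of Kummer sheaves from $\mathbb G_m$ to $\mathbb A^1$. So the nearby cycles functor $\Psi$ takes the generic fibre version of $\mathcal F$ to its special fibre version. By properness the same holds for $b_!\mathcal G_e$.

Every other standard family is the image of the natural map between two families of this kind. The functors $b_!$ and $\Psi$ are exact on perverse sheaves [Il, §4], so the statement passes to images. Now apply proper base change on $\overline X$. ∎

Let $\omega$, a primitive $n$-th root of unity, be the monodromy of $\mathcal L_\chi$. Choose $\zeta$ of $p$-power order with $\zeta^2=\omega$. Give $\mathbb Z^C$-graded vector spaces the braiding $\zeta^{(\mu(e),\mu(e'))}$ between degrees $e$ and $e'$.

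Let $\mathrm{Sh}$ be the quantum shuffle algebra. Its basis consists of the words in $C$, and its coproduct is deconcatenation. The Nichols algebra $B^C\subset\mathrm{Sh}$ is the subalgebra generated by the letters $\theta_c$. Write $B=B^I$.

Over $\mathbb C$, push a standard family forward to the symmetric powers of the line. By (2.1) it becomes a factorizable perverse sheaf with values in this braided category: the last factor of (2.1) is trivial when the groups of roots lie in disjoint discs, and its monodromy as the discs move is the braiding. We may therefore apply the following result.

**Theorem (Kapranov–Schechtman [KS, §3.3, Theorems 3.3.1 and 3.3.3]).** *Factorizable perverse sheaves $\mathcal G$ are equivalent to connected graded braided Hopf algebras $R=R(\mathcal G)$, with the following properties.*

1. *The space $R_e$ is an exact functor of $\mathcal G_e$.*
2. *The $!$, $!*$ and $*$ extensions of $L$ correspond to the free algebra, $B^C$ and $\mathrm{Sh}$.*
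3. *The bar complex computes the stalk at $0$, and dually the cobar complex computes compactly supported cohomology:*
$$H^{-k}(\mathcal G_e)_0=\operatorname{Tor}^R_k(\mathbb C,\mathbb C)_e,\qquad H_c^k(X_e,\mathcal G_e)=\operatorname{Cotor}_R^k(\mathbb C,\mathbb C)_e .$$

Taking Euler characteristics gives
$$\frac1{H_R(t)}=\sum_{e,k}(-1)^k\dim H^k(\mathcal G_e)_0\;t^e=\sum_{e,k}(-1)^k\dim H_c^k(X_e,\mathcal G_e)\,t^e.\tag{2.2}$$

### 2.3. Composition factors as new colours

We work over $\mathbb F_q$ again. A *diagonal factor* of a standard family $\mathcal G$ on $C$ is a composition factor of some $\mathcal G_e$, with $|e|\ge2$, that is supported on $\Delta_e$. By translation equivariance, we can list the diagonal factors with multiplicity as
$$\gamma_j\otimes\mathbb C_{\Delta_{\nu_j}}[1],\qquad j\in J,\quad \nu_j\in\mathbb N^C .$$
Then $C'=C\sqcup J$ is a colour set, with $\mu_j=\mu(\nu_j)$.

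For $c\in C$, let $\nu_c$ be the corresponding unit vector and let $\gamma_c=1$. For $e'\in\mathbb N^{C'}$, put $\nu(e')=\sum e'_c\nu_c$ and $\gamma^{e'}=\prod\gamma_c^{e'_c}$. Replacing each root of colour $c$ by a root with multiplicity vector $\nu_c$ gives a finite map $\pi\colon X_{e'}\to X_{\nu(e')}$.

**Lemma 2.** *The semisimplification of $\mathcal G_e$ is*
$$\mathcal G_e^{ss}\cong\bigoplus_{\nu(e')=e}\gamma^{e'}\otimes\pi_*IC_{e'} .$$
*Consequently*
$$\mathcal Z_{\mathcal G}(t)=\mathcal Z^{C'}\big(t,(\gamma_jt^{\nu_j})_j\big),\qquad H_{R(\mathcal G)}(t)=H_{B^{C'}}\big(t,(t^{\nu_j})_j\big).\tag{2.3}$$

*Proof.* Let $\mathcal H_e=\operatorname{gr}^W\mathcal G_e$. The weight filtration is functorial. It is compatible with étale pullback, external products and Kummer twists. So $\mathcal H$ inherits (2.1), including its symmetry.

Stratify $X_e$ by the multiset $\{e^1,\dots,e^s\}$ of multiplicity vectors of the distinct roots. By purity [BBD, 5.3.11], $\mathcal H_e$ is canonically a sum of middle extensions of perverse sheaves $\mathcal H_Y$ on the strata $Y$. Write $\mathcal H_{\Delta_e}=E_e[1]$, where $E_e$ is a Frobenius module. Its eigenvalues are the $\gamma_c$ for $c\in C'$ with $\nu_c=e$.

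Fix $Y$. Let $\widetilde Y$ be the space of distinct points $z_1,\dots,z_s$, and let $\Gamma\subset S_s$ be the stabilizer of $(e^1,\dots,e^s)$. The map $\widetilde Y/\Gamma\to Y$ is a universal homeomorphism. In (2.1), the inverse image of $Y$ is the disjoint locus in $\prod\Delta_{e^k}$. So the pullback of $\mathcal H_Y$ to $\widetilde Y$ is
$$E_{e^1}[1]\otimes\dots\otimes E_{e^s}[1]\otimes\mathcal L_\chi\Big(\prod_{k<l}(z_k-z_l)^{(\mu(e^k),\mu(e^l))}\Big),$$
with $\Gamma$ permuting the factors.

Replace each $E_{e^k}$ by its semisimplification and expand. The result is a sum over colourings of the points $z_k$ by colours $c\in C'$ with $\nu_c=e^k$. Each $\Gamma$-orbit of colourings is specified by a vector $e'$, and descends to $\gamma^{e'}\otimes\pi_*L_{e'}$. These sheaves are semisimple, and finite pushforward commutes with middle extension. This proves the first assertion.

Taking traces gives the first identity in (2.3). Taking Euler characteristics, and using Lemma 1 and (2.2), gives the second. ∎

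Put $\Lambda=\bigoplus_i\mathbb N\,n_i\alpha_i$, and call a colour $c$ *neutral* if $\mu_c\in\Lambda$. In that case $n$ divides $(\mu_c,\mu_c)/2$ and every $(\mu_c,\mu_{c'})$, so $\mathcal L_\chi(F_e)$ does not involve $f_c$.

The sheaf $IC_e$ is then an external product. Its factor of colour $c$ is the sign-isotypic part of the pushforward of $\mathbb C[m]$ along $\mathbb A^m\to\mathbb A^m/S_m$, where $m=e_c$. We record the consequence.

**(N)** For $m\ge2$, this factor has zero stalk at $0$ and zero $H_c^*$. For $m=1$, its stalk is a line in degree $-1$ with eigenvalue $1$, and its $H_c^*$ is a line in degree $1$ with eigenvalue $q$. Adding a neutral colour therefore multiplies $\mathcal Z^C$ by $1-qt_c$ and multiplies $H_{B^C}$ by $(1-t_c)^{-1}$.

## 3. The divided power family

Let $C=I\sqcup J$ be any colour set. Let $V_e$ be the locus where the $f_c$ are pairwise coprime and $f_j$ is squarefree for each $j\in J$. Define
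$$\mathcal P_e=\kappa_{!*}\iota_*L_e\ \subset\ (\kappa\iota)_*L_e .$$

If $e=m\alpha_i$ with $i\in I$, this inclusion is an equality. For every other $e$ with $|e|\ge2$, the curve $\Delta_e$ misses $V_e$. A middle extension has no quotient supported on the boundary, so for these $e$
$$H^{-1}(\mathcal P_e)_0=0.\tag{3.1}$$

Now $\operatorname{Tor}_1$ is the space of algebra generators. Hence $R(\mathcal P)$ is the subalgebra $A^C\subset\mathrm{Sh}$ generated by the letters $\theta_j$ for $j\in J$ and the *divided powers*
$$\theta_i^{(m)}=[\,i\,i\cdots i\,]\qquad(i\in I,\ m\text{ letters}).$$
Write $A=A^I$.

**Proposition 3.** *There are numbers $\lambda_i$ with $|\lambda_i|=q^{n_i/2}$ such that every diagonal factor $\gamma\otimes\mathbb C_{\Delta_\nu}[1]$ of $\mathcal P$ satisfies*
$$\nu=\sum_{i\in I}b_in_i\alpha_i,\qquad\gamma=\prod_i\lambda_i^{b_i}$$
*for some $b\in\mathbb N^I$. In particular, $\nu$ involves no colour of $J$.*

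*Proof.* A diagonal factor has weight $>|\nu|$, so
$$|\gamma|\ge q^{|\nu|/2}.\tag{3.2}$$

First take $\nu\in\mathbb N\alpha_i$. In the single colour $i$, the Hilbert series of $\mathrm{Sh}$ is $1/(1-t)$, and that of the Nichols algebra is $1+t+\dots+t^{n_i-1}$. By (2.3), there is no diagonal factor of degree less than $n_i$, and exactly one of degree $n_i$. Call its eigenvalue $\lambda_i$.

The resulting colour is neutral. By (N), this colour and $i$ together already account for $1/(1-t)$. So there are no other diagonal factors in degrees $\mathbb N\alpha_i$.

For $\nu=n_i\alpha_i$ we have an exact sequence
$$0\to IC_\nu\to\mathcal P_\nu\to\lambda_i\otimes\mathbb C_{\Delta_\nu}[1]\to0 .$$
The coalgebra $\mathrm{Sh}$ is cofree and $n_i\ge2$, so $H_c^*(X_\nu,\mathcal P_\nu)=0$. Therefore
$$q\lambda_i\text{ is the eigenvalue of Frobenius on }H_c^2(X_\nu,IC_\nu).\tag{3.3}$$
Deligne's bound gives $|\lambda_i|\le q^{n_i/2}$, and (3.2) gives equality.

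For the remaining degrees $\nu$ we use induction on $|\nu|$. The eigenvalue $\gamma$ occurs in $H^{-1}(\mathcal P_\nu^{ss})_0$. We have $H^0(\mathcal P_\nu^{ss})_0=0$. By (3.1) and the spectral sequence of a composition series, $\gamma$ must therefore also occur in $H^{-2}(\mathcal P_\nu^{ss})_0$.

The diagonal factors contribute nothing to this last group. The other summands in Lemma 2 involve only new colours of smaller degree, and these are neutral by induction. By (N), their nonzero stalks have the form
$$\gamma_1\cdots\gamma_s\otimes(IC_e)_0[s],\qquad e\in\mathbb N^C,\quad e+\nu_1+\dots+\nu_s=\nu,$$
where $1,\dots,s$ label distinct new colours. By induction $|\gamma_k|=q^{|\nu_k|/2}$. So an eigenvalue on $H^{-2}$ of this complex has modulus at most $q^{(|\nu|+s-2)/2}$, and (3.2) forces $s\ge2$.

On the other hand, $H^{s-2}(IC_e)_0\ne0$ with $s\geq 2$ forces $s=2$ and $e=0$. Thus $\nu=\nu_1+\nu_2$ and $\gamma=\gamma_1\gamma_2$. ∎

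Let $P_0$ be the multiset of degrees of the diagonal factors of $\mathcal P$. It does not depend on $J$. Let $m_b$ be the multiplicity of $\sum b_in_i\alpha_i$ in $P_0$, and put
$$u_i=\lambda_it_i^{n_i}=\lambda_i(-x_i)^{n_i}.$$
This defines the product $\mathcal D$ of Theorem B.

For a multiset $P$ in $\mathbb N^I\setminus\{0\}$ with finite multiplicities, let $\sigma_P(m)$ be the largest size of a submultiset of total height at most $m$. Only finitely many elements of $P$ have height below any given bound, so
$$\sigma_P(m)=o(m).\tag{3.4}$$

**Corollary 4.** *We have*
$$\mathcal Z_{\mathcal P}=\mathcal D\,\mathcal Z^C,\qquad H_{A^C}=H_{B^C}\prod_{\nu\in P_0}(1-t^\nu)^{-1}.$$
*The eigenvalues on $H_c^k(X_e,\mathcal P_e)$ have modulus at most $q^{(|e|+k+\sigma_{P_0}(|e|))/2}$.*

*Proof.* The identities follow from (2.3), (N) and Proposition 3. Each eigenvalue occurs in $H_c^k$ of $\mathcal P_e^{ss}$. By (N), that group is a sum of spaces
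$$q^s\gamma_1\cdots\gamma_s\otimes H_c^{k-s}(IC_{e-\nu_1-\dots-\nu_s})$$
involving $s$ distinct new colours. Such a space has weights at most $|e|+k+s$, and $s\le\sigma_{P_0}(|e|)$. ∎

## 4. The divided power algebra

### 4.1. The quantum Frobenius quotient

The next lemma is a version of Lusztig's quantum Frobenius map [Lu, Chapter 35].

**Lemma 5.** *The quotient $A/AB^+$ is the enveloping algebra of a quotient $\mathfrak l$ of the positive part of the Kac–Moody algebra of $(a^*_{ij})$. Moreover $m_b=\dim\mathfrak l_b\le\operatorname{mult}^*(b)$.*

*Proof.* Put $\omega_i=\zeta^{2d_i}$, which has order $n_i$, and put $\epsilon_i=\theta_i^{(n_i)}$. By the $q$-Lucas theorem, $A$ is generated by $B$ and the $\epsilon_i$. For $z$ of degree $\mu$ define
$$\operatorname{ad}_i^{(m)}z=\sum_{k=0}^m(-1)^k\omega_i^{k(k-1)/2}\zeta^{k(\alpha_i,\mu)}\,\theta_i^{(m-k)}z\,\theta_i^{(k)} .$$

Temporarily replace $\zeta$ by an indeterminate. Then $\operatorname{ad}_i^{(m)}$ is the $m$-th power of the skew derivation $\operatorname{ad}_i^{(1)}$, divided by a quantum factorial. For $j\ne i$, induction on $m$ gives Rosso's formula [Ro]:
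$$\operatorname{ad}_i^{(m)}\theta_j=\prod_{k=0}^{m-1}\big(1-\omega_i^{k+a_{ij}}\big)\,[\,i\cdots i\,j\,].\tag{4.1}$$
This vanishes for $m>-a_{ij}$. The Leibniz rule, applied to $\theta_j^{n_j}$, then gives
$$\operatorname{ad}_i^{(m)}\theta_j^{(n_j)}=0\qquad\text{for }m>-a_{ij}n_j.\tag{4.2}$$
Both are identities with Laurent polynomial coefficients, so they hold at our root of unity.

At the root of unity, (4.1) vanishes for $m=n_i$. Thus $\epsilon_i\theta_j\in\mathbb C^\times\theta_j\epsilon_i+B^+$. Also $\epsilon_i$ commutes with $\theta_i$. It follows that $AB^+$ is a two-sided Hopf ideal.

In the quotient, $\theta_i^{(m)}=0$ unless $n_i\mid m$, and $\theta_i^{(ln_i)}=\epsilon_i^l/l!$. So the quotient is generated by the primitive elements $\epsilon_i$. Its braiding $(\zeta^{d_in_i})^{a_{ij}n_j}$ is trivial: for odd $p$ we have $\zeta^{d_in_i}=1$, and for $p=2$ we have $\zeta^{d_in_i}=\pm1$ and $n_j$ even.

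By the Milnor–Moore theorem, the quotient is $U(\mathfrak l)$ for a Lie algebra $\mathfrak l$ generated by the $\epsilon_i$. Relation (4.2) with $m=n_i(1-a^*_{ij})$ becomes
$$(\operatorname{ad}\epsilon_i)^{1-a_{ij}^*}\epsilon_j=0.$$
These relations define the positive part of the Kac–Moody algebra [Kac, Theorem 9.11].

Finally, a connected graded braided Hopf algebra is free over a graded Hopf subalgebra [HS, §6.3]. So $H_A=H_BH_{U(\mathfrak l)}$. Comparison with Corollary 4 gives $m_b=\dim\mathfrak l_b$. ∎

### 4.2. Reduction modulo $p$

Because $\zeta$ has $p$-power order, $\mathcal O=\mathbb Z[\zeta]_{(1-\zeta)}$ is a discrete valuation ring with residue field $\mathbb F_p$. This is where the hypothesis on $n$ is essential.

Let $R$ be $A^C$, $A$ or $U(\mathfrak l)$. Each is defined over $\mathbb Q(\zeta)$. The $\mathcal O$-span of the monomials in the $\theta_i^{(m)}$ and the $\theta_j$ is an $\mathcal O$-form of $R$, free of finite rank in each degree. It is a Hopf algebra, because
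$$\Delta\theta_i^{(m)}=\sum_k\theta_i^{(k)}\otimes\theta_i^{(m-k)} .\tag{4.3}$$

Let $\overline R$ be its reduction. The braiding reduces to the trivial one, so $\overline R$ is an ordinary Hopf algebra over $\mathbb F_p$. It is cocommutative by (4.3). Its graded dual $\overline R^\vee$ is therefore commutative.

Let $\mathbf f$ be Lusztig's integral form over $\mathbb Z[v^{\pm1}]$. It is the algebra generated by the words $\theta_i^{(m)}$ in the shuffle algebra with $\zeta$ replaced by $v$. It is free over $\mathbb Z[v^{\pm1}]$, with Hilbert series
$$\prod_{\alpha>0}(1-t^\alpha)^{-\operatorname{mult}(\alpha)}$$
by [Lu, Theorems 14.4.3 and 33.1.3] and [Kac, Theorem 9.11]. Put $\overline{\mathbf f}=\mathbf f/(v-1,p)$. There are surjections of Hopf algebras
$$\overline{\mathbf f}\to\overline A\to\overline{U(\mathfrak l)}.$$

We use Borel's theorem [MM, Theorem 7.11]. It says that a connected graded commutative Hopf algebra over $\mathbb F_p$, finite-dimensional in each degree, is a tensor product of algebras $\mathbb F_p[z]$ and $\mathbb F_p[z]/(z^{p^a})$. Its proof applies to multigradings and gives homogeneous generators.

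**Lemma 6.** *Let $\overline R$ be a graded Hopf quotient of $\overline{\mathbf f}$. Then $\overline R^\vee$ is a polynomial ring. Let $P$ be the multiset of degrees of its generators. For $y\in\mathbb R_{>0}^I$,*
$$\sum_{\alpha>0}\operatorname{mult}(\alpha)y^\alpha<\infty\quad\Longrightarrow\quad\sum_{\beta\in P}y^\beta<\infty .$$

*Proof.* For any sequence $i_1,\dots,i_k$ in $I$, the element
$$\prod_{l=1}^k\Big(\sum_m\theta_{i_l}^{(m)}z_l^m\Big)$$
is group-like by (4.3). Pairing with it is a ring homomorphism $\overline R^\vee\to\mathbb F_p[z_1,\dots,z_k]$. These homomorphisms are jointly injective, since monomials in the divided powers span $\overline R$. Hence $\overline R^\vee$ is reduced. By Borel's theorem it is a polynomial ring.

In particular $S=\overline{\mathbf f}^\vee$ is a polynomial ring. By its Hilbert series, its generators are indexed by the positive roots, counted with multiplicity.

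Let $S'$ be the quotient of $S$ by the ideal generated by the augmentation ideal of $\overline R^\vee$. It is a Hopf algebra, and $H_S=H_{\overline R}H_{S'}$ by [MM, Theorem 4.4]. The indecomposables of $S'$ are a quotient of those of $S$. Borel's theorem therefore gives
$$H_{S'}=\prod_\alpha\frac{1-t^{h_\alpha\alpha}}{1-t^\alpha},\qquad h_\alpha\in\{1,p,p^2,\dots,\infty\}.$$
Here $\alpha$ runs over the multiset of positive roots, and $t^{\infty\alpha}=0$. So $P$ consists of the vectors $h_\alpha\alpha$ with $h_\alpha<\infty$. Under the hypothesis on $y$, all but finitely many roots have $y^\alpha<1$, and for these $y^{h_\alpha\alpha}\le y^\alpha$. ∎

For $\overline{U(\mathfrak l)}$, the multiset $P$ is $P_0$, by Lemma 5. Let $P_1$ be the multiset for $\overline A$.

**Proposition 7.** *The series $\Phi=H_{B^C}/H_B-1$ has nonnegative coefficients, and each of its monomials involves a colour of $J$. Moreover,*
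$$\sum_{e,k}\dim H_c^k(X_e,\mathcal P_e)\,z^kt^e\ \preceq\ \prod_{\beta\in P_1}(1+zt^\beta)\sum_{s\ge0}z^s\Phi(t)^s .$$

*Proof.* By Lemma 1 and the Kapranov–Schechtman theorem, the left side is the Poincaré series of the cobar complex of $A^C$. In each degree this complex has an $\mathcal O$-form consisting of finite free modules. The dimensions of its cohomology can only increase on reduction. So the left side is bounded by the Poincaré series of $\operatorname{Tor}(\mathbb F_p,\mathbb F_p)$ over $(\overline{A^C})^\vee$.

The Hopf algebra $\overline A$ is the part of $\overline{A^C}$ of $J$-degree zero. It is thus a Hopf retract of $\overline{A^C}$. The group scheme $\operatorname{Spec}(\overline{A^C})^\vee$ is therefore a semidirect product, which gives an isomorphism of graded algebras
$$(\overline{A^C})^\vee\cong\overline A^\vee\otimes K .$$
The augmentation ideal of $K$ lies in positive $J$-degree. By Corollary 4, $H_K=H_{A^C}/H_A=1+\Phi$.

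By Lemma 6, $\operatorname{Tor}$ over $\overline A^\vee$ is an exterior algebra, with series $\prod_{\beta\in P_1}(1+zt^\beta)$. The bar complex bounds $\operatorname{Tor}$ over $K$ by $\sum_s z^s\Phi^s$. The Künneth formula finishes the proof. ∎

## 5. Proofs of the theorems

Fix a set of squarefreeness and coprimality conditions on the colours $I$. Let $\mathcal G=\kappa_!\iota_{!*}L$ be the corresponding family, so that $Z_V(x)=\mathcal Z_{\mathcal G}(-x)$. Put $G=R(\mathcal G)$.

**Proposition 8.** *The series $H_G/H_B$ has nonnegative coefficients. Suppose that $y\in\mathbb R_{>0}^I$ satisfies*
$$\sum_{\alpha>0}\operatorname{mult}(\alpha)y^\alpha<\infty,\qquad(H_G/H_B)(y)<2 .$$
*Then $\mathcal D$ and $\mathcal DZ_V$ converge absolutely in the polydisc $|x_i|<q^{-1/2}y_i$.*

*Proof.* Since $|u_i|=|q^{1/2}x_i|^{n_i}$, the assertion for $\mathcal D$ is Lemma 6 applied to $P_0$.

Let $J$ index the diagonal factors of $\mathcal G$, with degrees $\mu_j$ and eigenvalues $\gamma_j$. Put $C=I\sqcup J$. The family $\mathcal G$ is a quotient of $(\kappa\iota)_!L$, so these factors have weight $<|\mu_j|$. That is,
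$$|\gamma_j|\le q^{|\mu_j|/2-1}.\tag{5.1}$$
By (2.3), the substitution $t_j=t^{\mu_j}$ turns $1+\Phi$ into $H_G/H_B$. This proves nonnegativity.

Let $\mathcal P$ be the divided power family on $C$. By (2.3) and Corollary 4, we have an identity of formal power series
$$\mathcal D(x)Z_V(x)=\sum_{e\in\mathbb N^C}\gamma^e\operatorname{tr}\big(\operatorname{Frob},R\Gamma_c(X_e,\mathcal P_e)\big)(-x)^{\mu(e)} .\tag{5.2}$$

Write $e=(e_I,e_J)$, and put $m=|\mu(e)|\geq|e|$ and $\sigma=\max(\sigma_{P_0},\sigma_{P_1})$. By Proposition 7, $H_c^k(X_e,\mathcal P_e)$ vanishes unless
$$k\le\sigma(m)+|e_J|.$$
By Corollary 4, all its eigenvalues then have modulus at most $q^{|e_I|/2+|e_J|+\sigma(m)}$. Multiplying by $\gamma^e$ and using (5.1) gives the bound $q^{m/2+\sigma(m)}$.

Suppose $q^{1/2}|x_i|\le\rho y_i$ for all $i$, with $\rho<1$. By (3.4), $\rho^mq^{\sigma(m)}$ is bounded. So the sum of the absolute values of the terms in (5.2) is at most a constant times
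$$\sum_{e,k}\dim H_c^k(X_e,\mathcal P_e)\,y^{\mu(e)}\ \le\ \prod_{\beta\in P_1}(1+y^\beta)\sum_{s\ge0}\big((H_G/H_B)(y)-1\big)^s .$$
This is finite by Lemma 6 and the hypotheses. ∎

### Proof of Theorem B

The bounds on $c_i$ and $m_b$ are Proposition 3 and Lemma 5. If no conditions are imposed, then $G=B$, and Proposition 8 gives convergence on $\Omega$.

In general $G$ is a quotient of the free algebra, so
$$H_G/H_B\preceq H_G\preceq\Big(1-\sum t_i\Big)^{-1}.$$
Both hypotheses of Proposition 8 therefore hold when $\sum y_i<\frac12$. ∎

### Proof of Theorem A

Take $n=2$ and the star-shaped diagram with centre $0$ and leaves $1,\dots,r$, with all $d_i=1$. Then $a^*_{ij}=a_{ij}$. We have $IC_{2\alpha_i}=\mathbb C[2]$, so (3.3) gives $\lambda_i=q$ and $u_i=qx_i^2$.

Let $V$ be the locus where $f_0$ is squarefree and prime to $f_1\cdots f_r$. On $V$, the sheaf $IC$ is a shift of the lisse sheaf $\mathcal L_\xi(\prod_{i\ge1}\operatorname{Res}(f_0,f_i))$. Hence, with $x_i=q^{-s_i}$,
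$$Z_V=\sum_DM(D;s)\,x_0^D,\qquad M(D;s)=\sum_{\substack{d\text{ monic, squarefree}\\ \deg d=D}}\ \prod_{i=1}^rL(s_i,\chi_d).$$

*The domain of continuation.* Put $\Pi=\prod_{i\ge1}(1+y_i)$. The positive root spaces involving $\alpha_0$ form a Lie algebra generated by $2^r$ vectors, of degrees $\alpha_0+\sum_{i\in S}\alpha_i$ for $S\subseteq\{1,\dots,r\}$. So
$$\sum_{\alpha>0}\operatorname{mult}(\alpha)y^\alpha\le\sum_{i\ge1}y_i+\sum_{k\ge1}(y_0\Pi)^k .$$
It also follows that only finitely many positive roots have a given $\alpha_0$-coefficient $k$, which we call their *level*.

The point $0\in X_e$ lies in $V$ only if $e_0=0$ or $e=\alpha_0$. In those cases the stalk of $\mathcal G_e$ is $\mathbb C[|e|]$, and otherwise it is zero. So (2.2) gives
$$H_G(y)=\big(\Pi^{-1}-y_0\big)^{-1}=\frac{\Pi}{1-y_0\Pi}.$$
The leaves generate an exterior algebra in $B$, so $H_B(y)\ge\Pi+y_0$.

At $y=(2^{-r-1},1,\dots,1)$ we have $y_0\Pi=\frac12$ and $H_G(y)=2\Pi<2(\Pi+y_0)$. The hypotheses of Proposition 8 therefore hold at a slightly larger point. We conclude that $\mathcal D$ and $\mathcal DZ_V$ are holomorphic near the closed polydisc
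$$|x_0|\le\rho_0:=2^{-r-1}q^{-1/2},\qquad|x_i|\le q^{-1/2}\quad(i\ge1).$$

*The expansion.* Fix $s$ with $\operatorname{Re}s_i=\frac12$, so that $|u_i|=1$ for $i\ge1$. The factors $1-qu_i$ of level zero do not vanish. A factor of level $k\ge1$ vanishes only on the circle
$$|x_0|=q^{-\frac12-\frac1{2k}} .$$
This circle lies inside $|x_0|=\rho_0$ exactly when $4^{(r+1)k}<q$. It never equals that circle, since $q$ is odd. Cauchy's theorem gives
$$M(D;s)=-\sum_{\substack{k\geq1\\4^{(r+1)k}<q}}\ \ \sum_{|z|=q^{-1/2-1/(2k)}}\operatorname*{Res}_{x_0=z}\frac{Z_V}{x_0^{D+1}}+O(\rho_0^{-D}).\tag{5.3}$$

At $s_1=\dots=s_r=\frac12$, the poles of level $k$ lie at the points $\eta\,q^{-1/2-1/(2k)}$ with $\eta^{2k}=1$. Their contribution is $q^{(1/2+1/(2k))D}$ times a quasi-polynomial in $D$ of period dividing $2k$. This is the stated expansion.

*The main term.* Let $q>4^{r+1}$ and $D=2g+1$. The roots of level one have multiplicity one. So for generic $s$ on the critical line, their contribution to (5.3) has the form
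$$q^D\sum_{S\subseteq\{1,\dots,r\}}R_S(s)\prod_{i\in S}u_i^{\,g}.$$
The functional equation is $L(s_i,\chi_d)=u_i^{\,g}L(1-s_i,\chi_d)$. Comparing the expansions of its two sides shows that $R_S$ is obtained from $R_\emptyset$ by replacing $s_i$ with $1-s_i$ for $i\in S$.

The function $R_\emptyset$ comes from the residues along $x_0=\pm q^{-1}$, so it is meromorphic in $x_1,\dots,x_r$ throughout the polydisc. For small $x_i$ it equals $\lim_D q^{-D}M(D;s)$. There the Dirichlet series converge absolutely, and this limit is the contribution of the terms in which $f_1\cdots f_r$ is a square.

The level one contribution is thus exactly the CFKRS recipe [CFKRS, AK]. It is also an integral over the boundary of a fixed annulus, so it is continuous in $s$. Letting each $s_i\to\frac12$ identifies $Q_1$. ∎
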